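\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{geometry}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{claim}[theorem]{Claim}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{question}[theorem]{Question}
\newcommand{\C}{\mathbb{C}}
\newcommand{\CP}{\mathbb{CP}}
\newcommand{\B}{\mathbb{B}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Ric}{\operatorname{Ric}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\vol}{\operatorname{vol}}
\newcommand{\op}{\mathrm{op}}
\newcommand{\ddb}{\sqrt{-1}\partial\bar\partial}

\begin{document}

\title[Fano manifolds and holomorphic sectional curvature]{Fano manifolds without K\"ahler metrics of nonnegative holomorphic sectional curvature}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
It has been conjectured that every Fano manifold carries a K\"ahler metric of positive holomorphic sectional curvature ($H>0$), and S.~Zhang recently proved this for surfaces. We show that it fails in all sufficiently large dimensions. With probability tending to one as $n\to\infty$, the double cover of $\mathbb{CP}^n$ branched along a random hypersurface of degree $2n$ has no K\"ahler metric with $H\geq 0$. These manifolds have Picard number one and admit K\"ahler-Einstein metrics of positive Ricci curvature.
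\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

On a K\"ahler manifold with curvature tensor $R$, the holomorphic sectional curvature in the direction of a nonzero $(1,0)$-vector $v$ is
\[
H(v)=\frac{R(v,\bar v,v,\bar v)}{|v|^4}.
\]
Two classical conditions lie between positive bisectional curvature and positive scalar curvature, namely $H>0$ and $\Ric>0$. By Yau's theorem \cite{Yau78}, the compact manifolds admitting a K\"ahler metric with $\Ric>0$ are the Fano manifolds. No such description is known for $H>0$, and Yau asked how this condition is related to rationality and unirationality \cite[Problem 67]{Yau93}. Heier-Wong \cite{HW} and X.~Yang \cite{YangX} proved that it implies rational connectedness, a property shared by all Fano manifolds.

Hitchin's metrics on Hirzebruch surfaces \cite{Hitchin} show that a manifold with $H>0$ need not be Fano. His construction was extended to projective bundles by Alvarez-Heier-Zheng \cite{AHZ}, and to all K\"ahler classes of Hirzebruch manifolds by Yang-Zheng \cite{YZ}, who also drew attention to the lack of examples among Fano complete intersections. For negative curvature, $H<0$ implies the existence of a K\"ahler metric with $\Ric<0$, by Wu-Yau \cite{WY} and Tosatti-Yang \cite{TY}. For positive curvature, the only implication left is the following.

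\begin{question}[Heier-Wong \cite{HW}, Broder \cite{Broder}]\label{q fano}
Does every Fano manifold admit a K\"ahler metric with $H>0$?
\end{question}

An affirmative answer is conjectured in \cite[Conjecture 1.3]{Broder}, and there has been recent progress around it. S.~Zhang \cite{Zhang} constructed metrics with $H>0$ on all projective toric manifolds and all rational surfaces, so the answer is yes in dimension two. Qing-Sun-Zhou \cite{QSZ} proved that every rationally connected manifold has uniformly RC-positive tangent bundle, so this consequence of $H>0$ gives no obstruction. On the negative side, Buttsworth et al.\ \cite{BHHPW} showed that one particular metric, the K\"ahler-Einstein metric of the third del Pezzo surface, does not have $H>0$. Sha-Wang \cite{SW} found uniruled manifolds on which every K\"ahler metric has negative total scalar curvature. On a Fano manifold, however, the total scalar curvature is always positive.

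In this paper we answer Question \ref{q fano} in the negative. Put $D=2n$ and consider the Kostlan random polynomial
\begin{equation}\label{kostlan}
f(x)=\sum_{|I|=D}\xi_I\sqrt{D!/I!}\;x^I,\qquad x\in\C^{n+1},
\end{equation}
where the $\xi_I$ are independent standard complex Gaussians. Let
\[
\pi:X_f=\{y^2=f(x)\}\longrightarrow\CP^n
\]
be the double cover branched along $\{f=0\}$. Almost surely $X_f$ is a Fano manifold. For a K\"ahler metric on $X_f$, let $\overline H>0$ denote the mean value of $H$ over the unit tangent bundle.

\begin{theorem}\label{main}
With probability tending to $1$ as $n\to\infty$, every K\"ahler metric on $X_f$ satisfies
\[
\min H<-\overline H<0.
\]
\end{theorem}

Every smooth $X_f$ is K\"ahler-Einstein by Arezzo-Ghigi-Pirola \cite[Theorem 3.2]{AGP}. Hence we obtain:

\begin{corollary}
In every sufficiently large dimension there is a K\"ahler-Einstein Fano manifold of Picard number one which admits no K\"ahler metric with $H\geq0$.
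\end{corollary}

We now describe the proof. Let $\omega_0=\ddb\log|x|^2$ be the Fubini-Study form, $dV$ its normalized volume, and $|f|=|f(x)|/|x|^D$ the pointwise norm of $f$. After scaling, any K\"ahler metric on $X_f$ is $\omega=\pi^*\omega_0+\ddb\varphi$, and then $\overline H=\frac2{n+1}$. We attach to $\omega$ the smooth probability measure
\begin{equation}\label{nu}
\nu=Z^{-1}e^{-\lambda\varphi}\,\frac{\pi^*dV}{|f|},\qquad \lambda=\frac54,
\end{equation}
where $Z$ is the normalizing constant. For $\epsilon>0$, let $\mathcal G_\epsilon\subset X_f$ be the set of points where all but at most $n^{1-\epsilon}$ eigenvalues of $\pi^*\omega_0$ with respect to $\omega$ are at least $\frac12n^{-2\epsilon}$. Theorem \ref{main} comes from two incompatible estimates for the mass of $\mathcal G_\epsilon$ near the ramification divisor.

\begin{proposition}[Upper bound]\label{upper}
There are absolute constants $\gamma,\gamma'\in(0,\frac1{10})$ and $C$ with the following property. Fix $\epsilon\in(0,\frac1{10})$ and put $\delta=n^{-\gamma}$. With probability tending to $1$, every K\"ahler metric $\omega\in[\pi^*\omega_0]$ with $H\geq-\frac2{n+1}$ satisfies
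\[
\nu\big(\mathcal G_\epsilon\cap\{|f|\leq\delta\}\big)\leq Cn^{6\epsilon}\delta^{1+\gamma'}.
\]
\end{proposition}

\begin{proposition}[Lower bound]\label{lower}
Fix $\epsilon,\gamma\in(0,\frac1{10})$ and put $\delta=n^{-\gamma}$. With probability tending to $1$, every K\"ahler metric $\omega\in[\pi^*\omega_0]$ satisfies
\[
\nu\big(\mathcal G_\epsilon\cap\{|f|\leq\delta\}\big)\geq n^{-2\epsilon}\delta.
\]
\end{proposition}

The idea behind Proposition \ref{upper} is as follows. A lower bound for $H$ controls the whole curvature tensor by the scalar curvature, with a constant independent of $n$. Then $d\pi$ varies slowly compared with $f$, and one expects $f$ to be distributed under $\nu$ like a complex Gaussian, which gives mass about $\delta^2$ to $\{|f|\leq\delta\}$. We prove a weak form of this by two integrations by parts. Here we need $\lambda>1$.

Proposition \ref{lower} involves no curvature. It says that no weight $e^{-\lambda\varphi}$ can remove the effect of the factor $|f|^{-1}$ in (\ref{nu}). The difficulty is that there is no a priori bound for $\varphi$. Since $\lambda$ exceeds Tian's $\alpha$-invariant of $X_f$, the measure $\nu$ really can concentrate along hyperplane sections. Using $\lambda<2$, we show in effect that nothing worse happens. This is a quantitative relative of Pukhlikov's theorem on log canonical thresholds of general double spaces \cite{Pukhlikov}, which we do not use.

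Section 2 contains preliminary facts. Propositions \ref{upper} and \ref{lower} are proved in Sections 3 and 4, which are independent of each other. In Section 5 we deduce Theorem \ref{main} and mention some remaining questions.

\section{Curvature and random double covers: preliminary results}

Throughout, $n$ is large. We use unitary frames and sum over repeated indices. We write $\Delta u=u_{i\bar i}$, $\Ric_{i\bar j}=R_{i\bar jk\bar k}$ and $S=\Ric_{i\bar i}$. The norm $|\cdot|$ of a tensor is its Hilbert-Schmidt norm, and $\|\cdot\|_{\op}$ is the operator norm.

If $\{f=0\}$ is smooth, then $X_f$ is smooth with $K_{X_f}^{-1}=\pi^*\mathcal O(1)$, and $b_2(X_f)=1$ by \cite{Lazarsfeld}. The form $|f|^{-1}\pi^*dV$ is a smooth positive volume form, with Ricci form $(n+1-\frac D2)\pi^*\omega_0=\pi^*\omega_0$. For $\omega\in[\pi^*\omega_0]$ the mean of $S$ is $n$, so $\overline H=\frac2{n+1}$ by Berger's averaging formula.

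\begin{lemma}[A dimension free curvature bound]\label{curv}
There is an absolute constant $C_0$ such that, if $H\geq-\frac2{n+1}$ at a point of a K\"ahler $n$-fold, then at this point $S':=S+n\geq0$ and
\[
|R|+\|\Ric\|_{\op}\leq C_0(S'+1).
\]
\end{lemma}

\begin{proof}
The tensor $R'_{i\bar jk\bar l}=R_{i\bar jk\bar l}+\frac1{n+1}(\delta_{ij}\delta_{kl}+\delta_{il}\delta_{kj})$ has Ricci tensor $\Ric'=\Ric+g$ and scalar curvature $S'$. For a standard complex Gaussian vector $v$, the random variable $Q=R'(v,\bar v,v,\bar v)$ is nonnegative, and Wick's formula gives
\[
\E Q=2S',\qquad \E Q^2=4S'^2+16|\Ric'|^2+4|R'|^2.
\]
A Gaussian polynomial of degree four satisfies $\|Q\|_4\leq9\|Q\|_2$ by hypercontractivity \cite[Chapter 5]{Janson}. By H\"older's inequality, $\|Q\|_2\leq81\|Q\|_1=162S'$. Since $|R-R'|\leq2$, the lemma follows.
\end{proof}

The Bombieri norm of a form written as in (\ref{kostlan}) is $\|f\|=(\sum|\xi_I|^2)^{1/2}$. It is unitarily invariant, so the restriction of a Kostlan polynomial to a linear subspace is again Kostlan. We have $\sup|f|\leq\|f\|$, and for forms of degrees $d_1,d_2$ we have (\cite{BBEM})
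\begin{equation}\label{bombieri}
\tbinom{d_1+d_2}{d_1}^{-1/2}\|p_1\|\|p_2\|\leq\|p_1p_2\|\leq\|p_1\|\|p_2\|.
\end{equation}

Let $f_a,f_{ab},f_{abc}$ be the covariant $(1,0)$-derivatives of $f$ as a section of $\mathcal O(D)$, and put $F=(f_{ab})$. At $[1:0:\cdots:0]$ they are the ordinary derivatives of $f(1,z)$. They are symmetric, and the commutation formulas give
\begin{equation}\label{commf}
\nabla_{\bar c}f_a=-D\delta_{ac}f,\qquad \nabla_{\bar c}f_{ab}=-(D-1)(\delta_{ac}f_b+\delta_{bc}f_a).
\end{equation}
Cauchy's estimate on $\{|z|\leq D^{-1/2}\}$ gives, for unit vectors $v_i$ and $j\leq3$,
\begin{equation}\label{cauchy}
|\nabla^jf(v_1,\dots,v_j)|\leq CD^{j/2}\sup|f|.
\end{equation}
Similarly, the polynomial $f$ is $CD\sup|f|$-Lipschitz on the unit sphere. Using a net of mesh $c/D$, we see that a Kostlan polynomial of degree $D$ on $\CP^k$ satisfies
\begin{equation}\label{suptail}
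\Pr(\sup|f|>t)\leq(CD)^{2k+2}e^{-t^2/4}.
\end{equation}

\begin{lemma}\label{regular}
With probability tending to $1$, the following hold at every point of $\CP^n$ and for every unit vector $v$, with absolute constants:
\[
\frac{|f|}{n^{1/2}}+\frac{|\nabla f|}{n}+\frac{\|F\|_{\op}}{n^{3/2}}+\frac{|\nabla^3f(v,\cdot,\cdot)|}{n^{5/2}}\leq C\sqrt{\log n},\qquad |F|^2\geq cn^4.
\]
\end{lemma}

\begin{proof}
The upper bounds follow from (\ref{cauchy}) and (\ref{suptail}). When they hold, $|F|$ is $n^C$-Lipschitz. At a fixed point, the $f_{ab}$ with $a<b$ are independent Gaussians of variance $D(D-1)$, so $|F|^2\geq n^4$ except with probability $e^{-cn^2}$. A union bound over a net of cardinality $n^{Cn}$ finishes the proof.
\end{proof}

\section{Curvature estimates and the proof of Proposition \ref{upper}}

In this section $X=X_f$ is smooth, $f$ satisfies Lemma \ref{regular}, and $H\geq-\frac2{n+1}$. All integrals are taken against $\nu$, and $C,c$ are absolute constants. Indices $i,j,k,l,p$ refer to $(X,\omega)$, and $a,b,c$ to $(\CP^n,\omega_0)$. Put
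\[
A=d\pi=(A^a_i),\qquad T=\nabla d\pi=(T^a_{ij}),\qquad E=n+|A|^2,\qquad \alpha_l=f_bA^b_l,
\]
and write $\nu=W\omega^n$. For every $(1,0)$-form $V$ we have
\begin{equation}\label{stokes}
\int(\nabla_{\bar k}V_k+V_k\nabla_{\bar k}\log W)=0.
\end{equation}

\subsection{Integral bounds}

\begin{lemma}\label{integral}
There is an absolute constant $\sigma\in(0,\frac1{16}]$ such that
\[
\int\Big(|R|+E+|\partial\log W|^2+\frac{|T|^2}E\Big)\leq Cn,\qquad \int E^{1+\sigma}\leq Cn^{1+\sigma}.
\]
Moreover $\int_{\{|f|\leq2\delta\}}|\alpha|^2\leq C\delta^2n^2$ for $n^{-1}\leq\delta\leq1$.
\end{lemma}

\begin{proof}
By (\ref{nu}), $\ddb\log W=\Ric-\pi^*\omega_0-\lambda(\omega-\pi^*\omega_0)$. Hence
\begin{equation}\label{logW}
\Delta\log W=S'+\tfrac14E-\tfrac52n.
\end{equation}
Integration gives $\int(S'+\frac14E+|\partial\log W|^2)=\frac52n$, and then $\int|R|\leq Cn$ by Lemma \ref{curv}.

With $P_{j\bar k}=A^a_j\overline{A^a_k}$, the commutation formula for the holomorphic tensor $A$ is
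\begin{equation}\label{commT}
\nabla_{\bar k}T^a_{jl}=R_{j\bar kl\bar p}A^a_p-P_{j\bar k}A^a_l-P_{l\bar k}A^a_j.
\end{equation}
It yields the Chern-Lu inequality $\Delta E\geq|T|^2-\|\Ric\|_{\op}E-2E^2$. Therefore
\begin{equation}\label{chernlu}
\Delta\log E\geq\Big(\frac{|T|^2}E-|\partial\log E|^2\Big)-C_0(S'+1)-2E,
\end{equation}
and the first bracket is nonnegative because $|\partial E|\leq|A||T|$. Take $\sigma=\min(C_0^{-1},\frac1{16})$. By (\ref{logW}) and (\ref{chernlu}), $\Delta\log(WE^\sigma)\geq\frac18E-3n$. Integrating against $WE^\sigma\omega^n$, we get
\[
\int\Big(\frac E8+|\partial\log(WE^\sigma)|^2\Big)E^\sigma\leq3n\int E^\sigma\leq Cn^{1+\sigma}.
\]
This bounds $\int E^{1+\sigma}$. Since $E\geq n$, it also gives $\int|\partial\log E|^2\leq Cn$. Now we integrate (\ref{chernlu}) and use (\ref{stokes}) to obtain $\int|T|^2/E\leq Cn$.

Finally, $\Phi=\log(1+|f|^2/\delta^2)$ satisfies $0\leq\Phi\leq C\log n$ and
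\[
\Delta\Phi\geq\frac{\delta^2|\alpha|^2}{(|f|^2+\delta^2)^2}-DE.
\]
Multiplying by $\Phi$ and using (\ref{stokes}) gives $\int|\partial\Phi|^2\leq Cn^2\log n$. Hence $\int\Delta\Phi\leq\int|\partial\Phi||\partial\log W|\leq Cn^2$, and the last assertion follows.
\end{proof}

\subsection{A test tensor}

By the chain rule,
\[
\nabla_j\alpha_l=h_{jl}+N_{jl},\qquad h_{jl}=f_{ab}A^a_jA^b_l,\qquad N_{jl}=f_bT^b_{jl}.
\]
We will pair this identity with a version of $h$ in which the large singular values of $A$ are damped. Two different levels of damping are needed. Set
\[
K=n^{1/5},\quad \tilde K=n^{1/10},\quad B=A(I+K^{-1}A^*A)^{-1},\quad \tilde B=A(I+\tilde K^{-1}A^*A)^{-1},
\]
\[
Y_{jb}=f_{ab}B^a_j,\qquad \tilde h_{jl}=Y_{jb}\tilde B^b_l.
\]
At a given point we choose frames with $A^a_i=\sqrt{\mu_a}\,\delta_{ai}$, and put
\[
\tau_a=\frac{\mu_a}{1+\mu_a/K},\qquad\tilde\tau_a=\frac{\mu_a}{1+\mu_a/\tilde K},\qquad\tau=\langle B,A\rangle=\sum_a\tau_a\leq E.
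\]
Then
\begin{equation}\label{positive}
\langle h,\tilde h\rangle=\sum_{a,b}\tau_a\tilde\tau_b|f_{ab}|^2\geq|\tilde h|^2.
\end{equation}

We have $\|B\|_{\op}\leq K^{1/2}$ and $|B|\leq|A|$. With $T_k=\nabla_kA$,
\[
\nabla_kB=(I+K^{-1}AA^*)^{-1}T_k(I+K^{-1}A^*A)^{-1},\qquad\nabla_{\bar k}B=-K^{-1}BT_k^*B.
\]
Thus $|\nabla B|,|\bar\nabla B|\leq|T|$, and the same statements hold for $\tilde B$ with $\tilde K$ in place of $K$. The vector $\beta^a=\nabla_{\bar k}B^a_k=-K^{-1}B^a_i\overline{T^c_{ik}}B^c_k$ satisfies $|\beta|\leq K^{-1/2}|A||T|$. By (\ref{commf}),
\begin{align}
\nabla_{\bar k}Y_{kb}&=-(D-1)(\tau+\tau_b)f_b+f_{ab}\beta^a\qquad(\text{no sum in }b),\label{divY}\\
\nabla_{\bar j}\tilde h_{jl}&=(\nabla_{\bar j}Y_{jb})\tilde B^b_l-\tilde K^{-1}\tilde h_{ji}\overline{T^c_{ij}}\tilde B^c_l.\label{divh}
\end{align}

Let $\delta=n^{-\gamma}$, with $\gamma\in(0,\frac1{10})$ to be chosen, and let $\Gamma=\delta^{-2/(2+\sigma)}\leq\delta^{-1}$. Fix a smooth function $\chi:[0,\infty)\to[0,1]$ which equals $1$ on $[0,1]$ and vanishes on $[2,\infty)$. Our cut-off function is
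\[
\theta=\chi\Big(\frac{|f|^2}{\delta^2}\Big)\,\chi\Big(\frac E{\Gamma n}\Big)\,\frac n{n+\tau}\,\frac{n^4}{n^4+|\tilde h|^2}.
\]
It is supported in $\Omega=\{|f|\leq2\delta,\ E\leq2\Gamma n\}$, and it satisfies $\theta\tau\leq n$ and $\theta|\tilde h|\leq n^2$.

We write $x\lesssim y$ if $x\leq C\delta^{-C}y$ for $n\geq n_0(\gamma)$, with $C$ absolute. This absorbs powers of $\log n$ and of $\Gamma$. Put $\Xi=n+|\alpha|+|T|+|\partial\log W|$. Lemma \ref{integral} gives
\begin{equation}\label{Xi}
\int_\Omega\Xi^2\lesssim n^2,\qquad\int|R|\lesssim n.
\end{equation}
On $\Omega$ we have $|A|\lesssim n^{1/2}$. So Lemma \ref{regular} and the formulas above give, on $\Omega$,
\begin{gather*}
\|Y\|_{\op}\lesssim K^{1/2}n^{3/2},\quad\|\tilde h\|_{\op}\lesssim Kn^{3/2},\quad|\tilde h|\lesssim K^{1/2}n^2,\quad|\beta|\lesssim K^{-1/2}n^{1/2}\Xi,\\
|\nabla\tilde h|+|\bar\nabla\tilde h|\lesssim K|A|\big(n^{5/2}+D|\nabla f|\big)+K^{1/2}\|F\|_{\op}|T|\lesssim Kn^2\Xi.
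\end{gather*}
Since $|\partial E|,|\partial\tau|\leq|A||T|$, it follows that
\[
|\partial\theta|+\theta|\partial\log W|\lesssim K\Xi,\qquad|\partial(\theta\tau)|+\theta\tau|\partial\log W|\lesssim nK\Xi.
\]

\subsection{Two integrations by parts}

The natural size of the integrals in the next two lemmas is $n^5$.

\begin{lemma}\label{first}
$\big|\int\theta\tau\langle N,\tilde h\rangle\big|\lesssim n^{5-1/10}$.
\end{lemma}

\begin{proof}
Apply (\ref{stokes}) to $V_k=\theta\,Y_{kb}T^b_{jl}\overline{\tilde h_{jl}}$. The term containing $\tau$ in (\ref{divY}) contributes $-(D-1)\theta\tau\langle N,\tilde h\rangle$. We bound the other terms on $\Omega$.

(1) The rest of (\ref{divY}) contributes at most
\[
\big(DK|\nabla f|+\|F\|_{\op}|\beta|\big)|T|\,\theta|\tilde h|\lesssim(Kn^3+K^{-1/2}n^4)\,\Xi^2.
\]

(2) By (\ref{commT}), the derivative of $T$ contributes at most
\[
(|R|+2|A|^2)\|Y\|_{\op}|A|\,\theta|\tilde h|\lesssim K^{1/2}n^4(|R|+n).
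\]

(3) The derivatives of $\tilde h$, $\theta$ and $W$ contribute at most
\[
\|Y\|_{\op}|T|\Big(|\nabla\tilde h|+|\tilde h|\big(|\partial\theta|+\theta|\partial\log W|\big)\Big)\lesssim K^2n^{7/2}\,\Xi^2.
\]

By (\ref{Xi}), the sum of their integrals is $\lesssim n^{6-1/10}$. Now divide by $D-1$.
\end{proof}

\begin{lemma}\label{second}
$\int\theta\tau\langle h,\tilde h\rangle\leq C\Gamma\delta^2n^5+C\delta^{-C}n^{5-1/20}$.
\end{lemma}

\begin{proof}
Apply (\ref{stokes}) to $V_j=\theta\tau\,\tilde h_{jl}\overline{\alpha_l}$. The derivative of $\bar\alpha$ contributes $\theta\tau\langle\tilde h,h+N\rangle$. For the derivative of $\tilde h$ we use (\ref{divh}). The first term of (\ref{divY}) contributes, in absolute value,
\[
(D-1)\theta\tau\sum_b(\tau+\tau_b)\tilde\tau_b|f_b|^2\leq2D\theta\tau^2|\alpha|^2\leq C\Gamma n^3|\alpha|^2.
\]
By Lemma \ref{integral}, its integral over $\Omega$ is at most $C\Gamma\delta^2n^5$. The three remaining terms are bounded on $\Omega$ by
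\begin{align*}
\theta\tau\|F\|_{\op}|\beta|\,\tilde K^{1/2}|\alpha|&\lesssim(\tilde K/K)^{1/2}n^3\,\Xi^2,\\
\theta\tau\tilde K^{-1/2}|\tilde h||T||\alpha|&\lesssim\tilde K^{-1/2}n^3\,\Xi^2,\\
\|\tilde h\|_{\op}|\alpha|\big(|\partial(\theta\tau)|+\theta\tau|\partial\log W|\big)&\lesssim K^2n^{5/2}\,\Xi^2.
\end{align*}
We conclude by (\ref{Xi}) and Lemma \ref{first}.
\end{proof}

\begin{proof}[Proof of Proposition \ref{upper}]
Choose $\gamma$ so small that $\delta^{-C}n^{-1/20}\leq\delta^2$ in Lemma \ref{second}. Consider a point of $\mathcal G_\epsilon$ with $|f|\leq\delta$ and $E\leq\Gamma n$. There $\tau\geq cn^{1-2\epsilon}$. Discarding at most $n^{1-\epsilon}$ rows and columns in (\ref{positive}) and using Lemma \ref{regular}, we get
\[
\langle h,\tilde h\rangle\geq cn^{-4\epsilon}\big(|F|^2-2n^{1-\epsilon}\|F\|_{\op}^2\big)\geq cn^{4-4\epsilon}.
\]
Since also $\langle h,\tilde h\rangle\geq|\tilde h|^2$, we have $\theta\tau\langle h,\tilde h\rangle\geq cn^{5-6\epsilon}$ at this point. This function is nonnegative everywhere, so Lemmas \ref{second} and \ref{integral} give
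\[
\nu(\mathcal G_\epsilon\cap\{|f|\leq\delta\})\leq Cn^{6\epsilon}\Gamma\delta^2+\nu\{E>\Gamma n\}\leq Cn^{6\epsilon}\Gamma\delta^2+C\Gamma^{-1-\sigma}.
\]
Finally $\Gamma\delta^2=\Gamma^{-1-\sigma}=\delta^{1+\gamma'}$ with $\gamma'=\sigma/(2+\sigma)$.
\end{proof}

\section{K\"ahler potentials and the proof of Proposition \ref{lower}}

Let $\omega=\pi^*\omega_0+\ddb\varphi$ be an arbitrary K\"ahler metric. Let $\varphi_1,\varphi_2$ be the values of $\varphi$ on the two sheets, and put
\[
\psi=\tfrac12(\varphi_1+\varphi_2),\qquad\psi^+=\max(\varphi_1,\varphi_2),\qquad Z_0=\int_{\CP^n}e^{-\lambda\psi}dV.
\]
Both $\psi$ and $\psi^+$ are continuous $\omega_0$-plurisubharmonic functions on $\CP^n$. We will compare $\nu$ with $|f|^{-1}e^{-\lambda\psi}dV$.

We do so on random slices $\Lambda=U(\CP^m)$, where $U\in U(n+1)$ is Haar distributed and $m$ is large but fixed. We identify $\Lambda$ with $\CP^m\supset\C^m$ through $U$. Integrals over subsets of $\C^k$ are taken against Lebesgue measure. For any ball $\mathcal Q\subset\C^m$ and any function $\Phi\geq0$ on $\CP^n$,
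\begin{equation}\label{average}
\E_U\int_{\mathcal Q}\Phi=\vol(\mathcal Q)\int_{\CP^n}\Phi\,dV.
\end{equation}
In this section $C,c$ may depend on $m$ and other fixed parameters, but never on $n$, $f$, $U$ or $\omega$.

Let $\mathcal L$ be the class of plurisubharmonic functions $u$ for which $u-\log(1+|z|^2)$ is bounded above. Let $\mathcal L^+$ be the subclass of continuous $u$ for which it is bounded. In unitary coordinates $z=(t,z')\in\C\times\C^{m-1}$ we write $u_t=u(t,\cdot)$, and $\B$ is the closed unit ball of $\C^{m-1}$. Finally we fix $q=100$ and assume $m>q+1$.

\subsection{Three lemmas on plurisubharmonic functions}

The first lemma says that the mass of $e^{-\lambda\psi}$ is not carried by rare slices.

\begin{lemma}\label{slices}
Let $Z_\Lambda$ be the mean of $e^{-\lambda\psi}$ over $\Lambda$. Then $\E_UZ_\Lambda^2\leq2Z_0^2$.
\end{lemma}

\begin{proof}
Consider the $L^2$ norm on $\C^{n+1}$ with weight $\exp(-\lambda(\psi+\log|y|^2)-|y|^2)$. Let $\mathcal H_j$ be the space of homogeneous polynomials of degree $j$, and let $\mathsf m_j:\mathcal H_j\to\mathcal H_{j+1}$ be multiplication by a unitary coordinate $y_0$, with $\mathsf m_{-1}=0$. The weight is circle invariant, so for $p\in\mathcal H_j$ the Bergman projection of $\bar y_0p$ is $\mathsf m_{j-1}^*p$. As $\psi+\log|y|^2$ is plurisubharmonic, H\"ormander's estimate for the minimal solution of $\bar\partial u=p\,d\bar y_0$ gives
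\[
\|\bar y_0p\|^2-\|\mathsf m_{j-1}^*p\|^2\leq\|p\|^2.
\]
Thus $\|\mathsf m_j\|_{\op}^2\leq j+1$ by induction, and $\|y_0^j\|^2\leq j!\,\|1\|^2$. Put $\mu=Z_0^{-1}e^{-\lambda\psi}dV$, and $s=|\langle x,y\rangle|^2$ for unit vectors $x,y$. Integrating out the radius, we obtain for every $x$
\[
\int s^j\,d\mu(y)\leq\frac{j!}{(n+1-\lambda)_j},\qquad\text{where }(r)_j=r(r+1)\cdots(r+j-1).
\]
For two independent uniform points of $\CP^k$, $s$ has density $k(1-s)^{k-1}$. Therefore
\[
\frac{\E_UZ_\Lambda^2}{Z_0^2}=\frac mn\iint(1-s)^{m-n}d\mu\,d\mu\leq\frac mn\sum_{j\geq0}\frac{(n-m)_j}{(n+1-\lambda)_j}=\frac mn\cdot\frac{n-\lambda}{m-\lambda}\leq2.\qedhere
\]
\end{proof}

The second lemma says that $e^{-\lambda u}$ can concentrate in only one direction. It rests on two known facts.

(a) If $v_i\to v$ in $L^1_{loc}$ are plurisubharmonic and $e^{-\frac85v}$ is integrable near a compact set, then the integrals of $e^{-\frac32v_i}$ over this set are bounded for large $i$. This is the semicontinuity theorem of Demailly-Koll\'ar \cite[Theorem 0.2]{DK}.

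(b) If $v\in\mathcal L(\C^m)$ and $e^{-\frac85v}$ is not integrable near $p$, then $v-\frac58\log|l|^2\in\frac38\mathcal L$ for some nonconstant affine function $l$ with $l(p)=0$.

To see (b), let $\mathcal J\neq\mathcal O$ be the multiplier ideal of $e^{-\frac85v}$ on $\CP^m$. Nadel's vanishing theorem gives $\chi(\mathcal J(j))=h^0(\mathcal J(j))=0$ for $1-m\leq j\leq0$. Hence $\mathcal J$ has the Hilbert polynomial of $\mathcal O(-1)$, and so it is the ideal of a hyperplane through $p$. Skoda's integrability criterion and Siu's decomposition then give (b). We refer to \cite{Demailly} for these theorems.

\begin{lemma}\label{tubes}
For every $u\in\mathcal L^+(\C^m)$ there are unitary coordinates $(t,z')$ such that
\[
\int_{|t|\leq1}\|e^{-u_t}\|^\lambda_{L^{3/2}(\B)}\leq C\int_{|t|\leq2}e^{-\lambda\sup_\B u_t}.
\]
\end{lemma}

\begin{proof}
A tube is a set $\{|t-a|\leq\rho\}\times\B$ in some unitary coordinates, with $|a|\leq3$ and $0<\rho\leq1$. Its weight is $\rho^2\exp(-\frac74\sup u)$, the supremum being taken over the tube. Choose a tube of maximal weight, and use its coordinates and its parameters $a,\rho$. The function $M(r)=\sup\{u:|t-a|\leq r,\ z'\in\B\}$ is convex in $\log r$. So if $\rho<1$, maximality implies
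\begin{equation}\label{slope}
M(r')-M(r)\geq\tfrac47\log(r'/r)^2\qquad\text{for }\rho\leq r\leq r'<\infty.
\end{equation}
For $|t|\leq1$, let $\mathcal D_t$ be the closed disc with center $t$ and radius $r=\frac14\min(1,\max(\rho,|t-a|))$. Note that $\rho\leq4r$ and $|t-a|\leq16r$.

\begin{claim}\label{claim}
The mean of $e^{-\frac32u}$ over $\mathcal D_t\times\B$ is at most $C\exp(-\frac32\sup_{\mathcal D_t\times\B}u)$.
\end{claim}

By the Claim and Jensen's inequality, the inequality of the lemma holds with both integrals taken over any one of these discs. By Besicovitch's theorem we can cover the unit disc by such discs with bounded overlap, and the lemma follows.

Suppose the Claim fails along a sequence $u_i,t_i$, with parameters $a_i,\rho_i,r_i$. Normalize $u_i$ to have supremum $0$ on $\mathcal D_{t_i}\times\B$, and put $v_i(w,z')=u_i(t_i+r_iw,z')$. After passing to a subsequence, $v_i\to v\in\mathcal L$ in $L^1_{loc}$, $(a_i-t_i)/r_i\to w_0$, and both $r_i$ and $\rho_i/r_i$ converge. By (a) and (b),
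\begin{equation}\label{split}
v-\tfrac58\log|l|^2\in\tfrac38\mathcal L,
\end{equation}
where $l$ vanishes at a point of $\{|w|\leq1\}\times\B$.

\emph{Case 1: $\rho_i/r_i\to0$.} Then $|w_0|\geq4$, so the hyperplanes $\{w=w_0\}$ and $\{l=0\}$ are different. By (\ref{slope}), $v\leq\frac47\log|w-w_0|^2+C$ for $|w-w_0|<1$ and $|z'|<1$. This contradicts (\ref{split}), since $\frac47>\frac38$.

\emph{Case 2: $\rho_i/r_i\geq c>0$.} Then $M_i(\rho_i)\geq-C$, so the maximal weight is at most $Cr_i^2$. If $r_i\to0$, then (\ref{slope}) and Hartogs' lemma give $\sup_{\{|w|\leq s\}\times\B}v\geq\frac47\log s^2-C$ for large $s$, and by (\ref{split}) $l$ must depend on $w$.

The hyperplane $\{l((t-t_i)/r_i,z')=0\}$ is at distance less than $3$ from the origin. Consider the tube of radius $\eta r_i$ about it, for a small fixed $\eta$. In the coordinates $(w,z')$ this tube lies in $\{|l|\leq C\eta\}$. It also lies in a fixed compact set, because $l$ depends on $w$ or else $r_i$ is bounded below. By (\ref{split}) and Hartogs' lemma, $v_i\leq\frac58\log\eta^2+C$ on it for large $i$. Its weight is therefore at least $cr_i^2\eta^{2-35/16}$, with $c$ independent of $\eta$. For small $\eta$ this contradicts maximality.
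\end{proof}

The third lemma finds, through most points, a line along which $u$ hardly increases. It combines Demailly's approximation with a Jacobian argument like the one used by Katz-Rogers \cite{KR} for the polynomial Wolff axioms.

\begin{lemma}\label{lines}
For every $u\in\mathcal L^+(\C^{m-1})$ there are a polynomial $g\neq0$ of degree at most $q$ and a measurable field of unit vectors $v(z)$ such that, with $G=\frac1q\log|g|^2$ and $u^\sharp(z)=\sup_{|\zeta|\leq1}u(z+\zeta v(z))$,
\[
\int_\B e^{q(G-u)}+\int_\B e^{\frac q2(u^\sharp-G)}\leq C.
\]
\end{lemma}

\begin{proof}
Give the polynomials of degree at most $q$ the norm $(\int|g|^2e^{-qu}dV)^{1/2}$, where $dV$ is the Fubini-Study volume of $\CP^{m-1}$. Let $\mathcal K=\sum|g_j|^2$ for an orthonormal basis. Then $e^{qu}\leq C\mathcal K$. Indeed, homogenize $u$, use the Ohsawa-Takegoshi theorem \cite{Demailly} to extend $\zeta^q$ from a line through the origin to the unit ball of $\C^m$, and take the homogeneous part of degree $q$.

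If $g$ is uniformly distributed on the unit sphere of this space, the expectation of $\mathcal K(z)^{1/2}/|g(z)|$ is a finite constant independent of $z$ and $u$. So we can fix a unit $g$ with $\int_{2\B}\mathcal K^{1/2}/|g|\leq C$. The first integral in the lemma is bounded because $g$ has norm one.

The condition that $g(z+\zeta v)$ be independent of $\zeta$ consists of $q$ homogeneous equations in $v\in\C^{m-1}$, so it has a unit solution. Choose one, $v(z)$, depending semialgebraically on $(g,z)$. Then $v$ is smooth off a closed null set. The maps $z\mapsto z+\zeta v(z)$ form a semialgebraic family in $(g,\zeta)$, so the number of isolated points in their fibers is uniformly bounded (see \cite{BCR}). Let $J_z(\zeta)$ be the real Jacobian. Since $g(z+\zeta v(z))=g(z)$, the area formula gives
\[
\int_\B|J_z(\zeta)|\,\frac{\mathcal K(z+\zeta v(z))^{1/2}}{|g(z)|}\leq C\int_{2\B}\frac{\mathcal K^{1/2}}{|g|}\leq C\qquad\text{for }|\zeta|\leq1.
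\]
Now $J_z$ is a polynomial in $\zeta,\bar\zeta$ of degree at most $2m$ with $J_z(0)=1$. Also $\mathcal K(z+\zeta v)^{1/2}$ is the norm of a vector of polynomials in $\zeta$ of degree at most $q$. By compactness of unit spheres in finite dimension,
\[
\int_{|\zeta|\leq1}|J_z(\zeta)|\,\mathcal K(z+\zeta v)^{1/2}\geq c\sup_{|\zeta|\leq1}\mathcal K(z+\zeta v)^{1/2}\geq ce^{\frac q2u^\sharp(z)}.
\]
Integrating the previous inequality in $\zeta$ bounds the second integral.
\end{proof}

\subsection{Two lemmas on random polynomials}

Here $f$ denotes the restriction of our polynomial to a slice. It is a Kostlan polynomial of degree $D=2n$ on $\CP^m$. Put $\Sigma=\max(1,\sup_{\CP^m}|f|)$. By (\ref{suptail}), $\E\Sigma^4\leq C\log^2n$. The random variables $M_1,M_2$ below depend only on this restriction, and not on $\omega$.

\begin{lemma}[A Harnack inequality between the two sheets]\label{harnack}
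For any $m$ and $\epsilon>0$ there is a random variable $M_1\geq1$ with $\E M_1^8\leq Cn^\epsilon$ such that, for every $\omega$ and every line $\ell\subset\CP^m$,
\[
\sup_\ell\psi^+\leq\sup_\ell\psi+\log M_1.
\]
\end{lemma}

\begin{proof}
\emph{Step 1.} Let $N=2m+4$, and let $\mathcal P_d$ be the space of binary forms of degree $d$. Using Bombieri norms, define
\[
\kappa=\min\operatorname{dist}\big(f|_\ell,\ p^2\mathcal P_{D-2N}\big)/\|f\|\leq1.
\]
Here $\ell$ runs over the lines, parametrized by orthonormal pairs, and $p$ over the unit forms in $\mathcal P_N$. There are at most $4m+2N+6$ real parameters, and by (\ref{bombieri}) the quantity being minimized is $CD^N$-Lipschitz in them. For fixed parameters it is the length of $2N$ coordinates of a uniform unit vector in $\C^d$, where $d=\binom{D+m}m$. So it is at most $s$ with probability at most $(ds^2)^{2N}$. A net of mesh $cD^{-N}s$ gives $\Pr(\kappa\leq s)\leq Cn^{C_m}s^2$, where $C_m$ depends only on $m$. Hence $\E\kappa^{-1}\leq Cn^{C_m}$.

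\emph{Step 2.} Fix a large integer $J$, and assume $D\geq8JN+24J^2$. On a line $\ell$ write $f|_\ell$ as a multiple of $\prod l_j$, with unit linear forms $l_j$. We use the chordal distance, for which $|l_j|$ is the distance to the zero of $l_j$. Put
\[
\rho=cD^{-N}\kappa,\qquad r=4^{-4J-1}\kappa^{4J/D},
\]
with $c$ small. Call a zero isolated if it is simple and no other zero is within $\rho$ of it. We claim that there are $J$ isolated zeros with mutual distances at least $r$.

If there were $N$ disjoint pairs of zeros, each pair at distance at most $2\rho$, then merging each pair and using (\ref{bombieri}) would give $\kappa\leq CD^N\rho<\kappa$. So a maximal family of such pairs has fewer than $N$ members. A zero which is neither paired nor isolated lies within $\rho$ of a paired zero, and each paired zero has at most one such neighbor. Thus all but $4N$ zeros are isolated.

Next suppose that $k\geq D/(2J)$ zeros lie within $r$ of the zero of a unit linear form $l$. Up to phases, their factors are $l+e_j$ with $\|e_j\|\leq2r$. Their product has norm at least $2^{-D/2}$, and it is within $2^k(2r)^{k-2N}$ of a multiple of $l^{2N}$. By (\ref{bombieri}), $\kappa\leq4^D(2r)^{D/(4J)}<\kappa$, which is absurd. Hence a maximal $r$-separated set of isolated zeros has at least $J$ elements, as claimed.

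\emph{Step 3.} Let $M=\sup_\ell\psi^+$ and $M'=\sup_\ell\psi$. Let $s$ be a unitary affine coordinate on $\ell$ centered at an isolated zero. The map $s=\rho\zeta^2$, $|\zeta|\leq1$, lifts to $X_f$, and $\pm\zeta$ go to the two sheets. The function $\varphi+\log(1+|s|^2)-M-1$ is subharmonic and nonpositive in $\zeta$, with mean at most $M'-M$ on the unit circle. The Poisson kernel is at least $\frac13$ for $|\zeta|\leq\frac12$. Therefore
\[
\psi^+\leq M+1-\tfrac13(M-M')
\]
on the chordal disc of radius $\rho/8$ about each isolated zero.

Let $p$ be the product of the $J$ linear forms found in Step 2. Outside the corresponding $J$ discs, $\psi^+-\frac1J\log|p|^2$ is subharmonic and $\frac\rho8(\frac r2)^{J-1}\leq|p|\leq1$. By the maximum principle,
\[
M\leq M+1-\tfrac13(M-M')+\tfrac2J\log\tfrac8\rho+2\log\tfrac2r.
\]
So we may take $M_1=C(D^N/\kappa)^{7/J}$. By Step 1, $\E M_1^8\leq Cn^{56(N+C_m)/J}$ for $J\geq56$, and we choose $J$ large.
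\end{proof}

The next lemma says that $f$ is almost independent of every polynomial of bounded degree. The proof uses Weyl differencing, in the form of Gowers' uniformity norms \cite{Gowers}.

\begin{lemma}\label{uniform}
Given $\epsilon>0$, for all large $m$ there is a random variable $M_2\geq1$ with $\E M_2^4\leq Cn^\epsilon$ and the following property. For all unitary coordinates $(t,z')$, all $|t|\leq1$, all $a\in(0,1]$, and all polynomials $g(z')\neq0$ of degree at most $q$,
\[
\int_{\{t\}\times\frac12\B}|g|^{-a}|f|^{-20/19}\leq M_2\,\big\||g|^{-a}\big\|_{L^{21/20}(\B)}.
\]
\end{lemma}

\begin{proof}
Let $\hat f(z)=f(1,z)(1+|z|^2)^{-D/2}$. Then $|\hat f|=|f|$ and $|d\hat f|\leq CD\Sigma$. For $\xi\in\C$ with $|\xi|\geq1$, put $e_\xi=\exp(\sqrt{-1}\re\bar\xi\hat f)$ and
\[
\Theta(\xi)=\sup_P\Big|\int_{|z|\leq3}e_\xi\,e^{\sqrt{-1}P}\Big|,
\]
where $P$ runs over the real polynomials of degree at most $q$. Apply the Cauchy-Schwarz inequality $q+1$ times. Since differences of order $q+1$ annihilate $P$, we get
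\[
\Theta(\xi)^{2^{q+1}}\leq C\int\exp\Big(\sqrt{-1}\re\bar\xi\sum_{I}(-1)^{|I|}\hat f(z_I)\Big)\,dz\,dh_1\cdots dh_{q+1}.
\]
Here $I$ runs over the subsets of $\{1,\dots,q+1\}$, $z_I=z+\sum_{i\in I}h_i$, and we integrate over the set where all $|z_I|\leq3$.

The expectation of the integrand is $\exp(-|\xi|^2\varsigma^2/4)$, where $\varsigma$ is the norm of the functional $f\mapsto\sum(-1)^{|I|}\hat f(z_I)$. Let $J=2^{q+1}-1$ and $d=\min_{I\neq\emptyset}|z_I-z|$. Test this functional on $l^{D-J}\prod_{I\neq\emptyset}l_I$, where $l,l_I$ are unit linear forms with $|l|(z)=1$, $l_I(z_I)=0$ and $|l_I|(z)\geq cd$. By (\ref{bombieri}) we get $\varsigma\geq(cd)^J$. The set $\{d\leq|\xi|^{-1/(2J)}\}$ has measure at most $C|\xi|^{-m/J}$, and off it the expectation is at most $e^{-c|\xi|}$. Hence $\E\,\Theta(\xi)^{2^{q+1}}\leq C|\xi|^{-m/J}$. Fix $L\geq\max(100,24/\epsilon)$, and take $m$ so large that
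\[
(\E\,\Theta(\xi)^4)^{1/4}\leq C|\xi|^{-3L-2}.
\]

We now pass to hyperplanes. Fix a cut-off function $\chi(z')$ supported in $\B$ and equal to $1$ on $\frac12\B$. In the integral $\int\chi\,e_\xi(t,z')e^{\sqrt{-1}P(z')}dz'$, average the variable $t$ against a smooth bump of width $s=D^{-1}|\xi|^{-L-1}$. This changes the integral by at most $C\Sigma|\xi|^{-L}$. The product of the bump and $\chi$ is a superposition of linear phases of total mass at most $Cs^{-2}$. So, uniformly in the coordinates, in $t$ and in $P$, the integral is bounded by
\[
\vartheta(\xi)=C\big(\Sigma|\xi|^{-L}+D^2|\xi|^{2L+2}\Theta(\xi)\big),\qquad\text{where }(\E\,\vartheta(\xi)^4)^{1/4}\leq CD^2|\xi|^{-L}.
\]
Put $M=1+\int_{|\xi|\geq1}\vartheta^{3/L}$. By Minkowski's inequality, $\E M^4\leq CD^{24/L}\leq Cn^\epsilon$.

Let $\phi\geq0$ be a smooth function on $\C$ which equals $1$ on the unit disc and is supported in the disc of radius $2$. Let $V(s)=\vol(\B\cap\{|g|\leq2s\})$. Expanding $\phi(\hat f/\eta)$ and $\phi(g/s)$ in Fourier integrals, we find on $\{t\}\times\B$, for all $\eta,s>0$,
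\[
\int\chi\,\phi(\hat f/\eta)\,\phi(g/s)\leq C\eta^2\Big(V(s)+\int_{|\xi|\geq1}\min\big(V(s),\vartheta(\xi)\big)\Big)\leq CM\eta^2V(s)^{1-3/L}.
\]
Summing over dyadic $\eta\leq1$, the integral of $|f|^{-20/19}$ over $\{t\}\times(\frac12\B\cap\{|g|\leq s\})$ is at most $CMV(s)^{1-3/L}$. We may scale $g$ so that $\||g|^{-a}\|_{L^{21/20}(\B)}=1$. Then $V(y^{-1/a})\leq C\min(1,y^{-21/20})$. Since $\frac{21}{20}(1-\frac3L)>1$, integration over $y>0$ proves the lemma with $M_2=CM$.
\end{proof}

\subsection{The mass near the ramification divisor}

\begin{proof}[Proof of Proposition \ref{lower}]
Fix $m$ so large that Lemma \ref{uniform} applies and $\epsilon(m-1)\geq12$. Now $M_1,M_2,\Sigma$ are functions of $(f,U)$. By Fubini's theorem and Markov's inequality, with probability tending to $1$ the polynomial $f$ satisfies
\begin{equation}\label{goodf}
\E_U(M_1^2M_2)^2\leq n^{3\epsilon/2},\qquad{\Pr}_U(\Sigma>n^{\epsilon/4})\leq n^{-\epsilon/8}.
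\end{equation}
Fix such an $f$ and any $\omega$. On each slice let $u=\psi+\log(1+|z|^2)\in\mathcal L^+$, and use the coordinates of Lemma \ref{tubes}. That lemma gives
\begin{equation}\label{chain}
\int_{|z|\leq\frac12}e^{-\lambda\psi}\leq C\int_{|t|\leq1}\|e^{-u_t}\|^\lambda_{L^{3/2}(\B)}\leq C\int_{|t|\leq2}e^{-\lambda\sup_\B u_t}\leq CZ_\Lambda.
\end{equation}

\emph{Step 1: $Z\leq n^\epsilon Z_0$.} Apply Lemma \ref{lines} to $u_t$, where $|t|\leq1$. On the line through $(t,z')$ with direction $v(z')$ we have $\sup\psi\leq u_t^\sharp(z')+C$, because $u_t\in\mathcal L$. Thus $\psi^+\leq u_t^\sharp+\log M_1+C$ on $\{t\}\times\B$ by Lemma \ref{harnack}. Since $\varphi_i\geq2\psi-\psi^+$,
\[
-\varphi_i\leq-G+(u_t^\sharp-G)+2(G-u_t)+\log M_1+C.
\]
Use H\"older's inequality with exponents $\frac{20}{19},40,40$, then Lemmas \ref{lines} and \ref{uniform}. As $\lambda\cdot\frac{20}{19}\cdot\frac{21}{20}<\frac75$, we obtain
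\[
\int_{\{t\}\times\frac12\B}\frac{e^{-\lambda\varphi_1}+e^{-\lambda\varphi_2}}{|f|}\leq CM_1^2M_2\|e^{-G}\|^\lambda_{L^{7/5}(\B)}.
\]
By Lemma \ref{lines} again, $\|e^{-G}\|_{L^{7/5}}\leq\|e^{u_t-G}\|_{L^{21}}\|e^{-u_t}\|_{L^{3/2}}\leq C\|e^{-u_t}\|_{L^{3/2}}$. Integrate in $t$ and average over $U$. By (\ref{average}), (\ref{chain}), Lemma \ref{slices} and (\ref{goodf}),
\[
Z\leq C\,\E_U(M_1^2M_2Z_\Lambda)\leq Cn^{3\epsilon/4}Z_0\leq n^\epsilon Z_0.
\]

\emph{Step 2: $\int_{\{|f|\leq\delta\}}e^{-\lambda\psi}dV\geq cn^{-\epsilon/2}\delta^2Z_0$.} Consider a slice with $\Sigma\leq n^{\epsilon/4}$. Let $\Phi$ equal $\log(|f|^2/\delta^2)$ where $|f|\geq\delta$, and $|f|^2/\delta^2-1$ elsewhere. It is $C^{1,1}$, and $|\Phi|\leq C\log n$. We have $\ddb\Phi=-D\omega_0$ on $\{|f|>\delta\}$, and $\ddb\Phi\leq CD\Sigma^2\delta^{-2}\omega_0$ elsewhere by (\ref{cauchy}). Integrate the Laplacian of $\Phi(t,\cdot)$ against a fixed cut-off function in $\B$. The result is $O(\log n)=o(D)$, and therefore
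\[
\vol\{z'\in\B:|f|(t,z')\leq\delta\}\geq cn^{-\epsilon/2}\delta^2\qquad\text{for all }|t|\leq2.
\]
By (\ref{chain}),
\[
\int_{\{|z|\leq3,\ |f|\leq\delta\}}e^{-\lambda\psi}\geq cn^{-\epsilon/2}\delta^2\int_{|z|\leq\frac12}e^{-\lambda\psi}.
\]
By Lemma \ref{slices} and (\ref{goodf}), the other slices contribute $o(Z_0)$ to $\E_U\int_{|z|\leq1/2}e^{-\lambda\psi}$. Step 2 now follows from (\ref{average}).

\emph{Step 3: the eigenvalues.} Let $\omega_\psi=\omega_0+\ddb\psi$. Let $\mathcal E\subset\{f\neq0\}$ be the set where $\omega_\psi$ has at least $n^{1-\epsilon}$ eigenvalues $\geq n^{2\epsilon}$ with respect to $\omega_0$. Since $\omega\leq2\pi^*\omega_\psi$, the preimage of $\{f\neq0\}\setminus\mathcal E$ lies in $\mathcal G_\epsilon$. We claim that $\int_{\mathcal E}e^{-\lambda\psi}dV\leq Cn^{-2}Z_0$.

Let $\mathcal E_U\subset\Lambda\cap\{f\neq0\}$ be the set where $\omega_\psi|_\Lambda\geq\frac12n^\epsilon\omega_0|_\Lambda$. The total Monge-Amp\`ere mass of $u_t\in\mathcal L^+$ is $(2\pi)^{m-1}$. So $\mathcal E_U$ meets each $\{t\}\times\B$, $|t|\leq1$, in a set of volume at most $Cn^{-\epsilon(m-1)}\leq Cn^{-12}$. By H\"older's inequality and (\ref{chain}),
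\[
\int_{\mathcal E_U\cap\{|z|\leq\frac12\}}e^{-\lambda\psi}\leq Cn^{-2}Z_\Lambda.
\]
Now fix $z$ and condition on the point $x=U(z)$. Then $T_x\Lambda$ is a uniformly distributed $m$-plane. Suppose that $x\in\mathcal E$, and let $\Pi$ be the projection to the sum of the eigenspaces with eigenvalues $\geq n^{2\epsilon}$. By the law of large numbers, with probability at least $\frac12$ we have $|\Pi v|^2\geq\frac12n^{-\epsilon}|v|^2$ for all $v\in T_x\Lambda$. In that case $x\in\mathcal E_U$. Averaging the last display over $U$ proves the claim.

Finally, $e^{-\lambda\varphi_1}+e^{-\lambda\varphi_2}\geq e^{-\lambda\psi}$. The three steps give
\[
\nu(\mathcal G_\epsilon\cap\{|f|\leq\delta\})\geq\frac1{Z\delta}\int_{\{|f|\leq\delta\}\setminus\mathcal E}e^{-\lambda\psi}dV\geq\frac{cn^{-\epsilon/2}\delta^2-Cn^{-2}}{n^\epsilon\delta}\geq n^{-2\epsilon}\delta.\qedhere
\]
\end{proof}

\section{The proof of Theorem \ref{main} and further questions}

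\begin{proof}[Proof of Theorem \ref{main}]
Take $\gamma,\gamma'$ from Proposition \ref{upper}, and put $\epsilon=\gamma\gamma'/10$. With probability tending to $1$, $X_f$ is smooth and the conclusions of Propositions \ref{upper} and \ref{lower} both hold. Suppose that such an $X_f$ has a K\"ahler metric with $H\geq-\overline H$. Since $b_2(X_f)=1$, we may scale the metric into the class $[\pi^*\omega_0]$, and then $H\geq-\frac2{n+1}$. The two propositions give
\[
n^{-2\epsilon}\delta\leq Cn^{6\epsilon}\delta^{1+\gamma'}=Cn^{-4\epsilon}\delta,
\]
which is false for large $n$.
\end{proof}

We close with two remarks on the scope of the argument. First, some of our constants come from compactness, so we do not obtain an explicit dimension. The method says nothing about threefolds. Secondly, the proof uses quantitative properties of $f$. It covers most polynomials in the sense of the Kostlan measure, but we do not claim that it covers a Zariski open set. The hypersurfaces discussed in \cite{YZ} also remain open.

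\begin{question}
What is the smallest dimension of a Fano manifold with no K\"ahler metric of $H>0$? Does a smooth cubic threefold, quartic threefold or sextic double solid admit such a metric?
\end{question}

\begin{thebibliography}{99}

\bibitem{AHZ} A. Alvarez, G. Heier, F. Zheng, \emph{On projectivized vector bundles and positive holomorphic sectional curvature}, arXiv:1606.08347.

\bibitem{AGP} C. Arezzo, A. Ghigi, G. P. Pirola, \emph{Symmetries, quotients and K\"ahler-Einstein metrics}, J. Reine Angew. Math. 591 (2006), 177--200.

\bibitem{BBEM} B. Beauzamy, E. Bombieri, P. Enflo, H. L. Montgomery, \emph{Products of polynomials in many variables}, J. Number Theory 36 (1990), 219--245.

\bibitem{BCR} J. Bochnak, M. Coste, M.-F. Roy, \emph{Real algebraic geometry}, Springer, 1998.

\bibitem{Broder} K. Broder, \emph{Some remarks on the Wu-Yau theorem}, arXiv:2306.06509.

\bibitem{BHHPW} T. Buttsworth, W. Hadden, E. Heyes, D. Platt, T. Wiseman, \emph{The K\"ahler-Einstein metric on the third Del Pezzo surface}, arXiv:2609.32655.

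\bibitem{Demailly} J.-P. Demailly, \emph{Analytic methods in algebraic geometry}, International Press, 2012.

\bibitem{DK} J.-P. Demailly, J. Koll\'ar, \emph{Semi-continuity of complex singularity exponents and K\"ahler-Einstein metrics on Fano orbifolds}, Ann. Sci. \'Ecole Norm. Sup. 34 (2001), 525--556.

\bibitem{Gowers} W. T. Gowers, \emph{A new proof of Szemer\'edi's theorem}, Geom. Funct. Anal. 11 (2001), 465--588.

\bibitem{HW} G. Heier, B. Wong, \emph{On projective K\"ahler manifolds of partially positive curvature and rational connectedness}, arXiv:1509.02149.

\bibitem{Hitchin} N. Hitchin, \emph{On the curvature of rational surfaces}, Proc. Sympos. Pure Math. 27, Part 2 (1975), 65--80.

\bibitem{Janson} S. Janson, \emph{Gaussian Hilbert spaces}, Cambridge University Press, 1997.

\bibitem{KR} N. H. Katz, K. M. Rogers, \emph{On the polynomial Wolff axioms}, Geom. Funct. Anal. 28 (2018), 1706--1716.

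\bibitem{Lazarsfeld} R. Lazarsfeld, \emph{A Barth-type theorem for branched coverings of projective space}, Math. Ann. 249 (1980), 153--162.

\bibitem{Pukhlikov} A. V. Pukhlikov, \emph{Birational geometry of Fano direct products}, Izv. Math. 69 (2005), 1225--1255.

\bibitem{QSZ} C. Qing, H. Sun, X. Zhou, \emph{Uniform RC-positivity of tangent bundles}, arXiv:2609.27556.

\bibitem{SW} Z. Sha, J. Wang, \emph{Uniruledness and the sign of total scalar curvature}, arXiv:2609.26640.

\bibitem{TY} V. Tosatti, X. Yang, \emph{An extension of a theorem of Wu-Yau}, J. Differential Geom. 107 (2017), 573--579.

\bibitem{WY} D. Wu, S.-T. Yau, \emph{Negative holomorphic curvature and positive canonical bundle}, Invent. Math. 204 (2016), 595--604.

\bibitem{YZ} B. Yang, F. Zheng, \emph{Hirzebruch manifolds and positive holomorphic sectional curvature}, Ann. Inst. Fourier 69 (2019), 2589--2634.

\bibitem{YangX} X. Yang, \emph{RC-positivity, rational connectedness and Yau's conjecture}, Camb. J. Math. 6 (2018), 183--212.

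\bibitem{Yau78} S.-T. Yau, \emph{On the Ricci curvature of a compact K\"ahler manifold and the complex Monge-Amp\`ere equation, I}, Comm. Pure Appl. Math. 31 (1978), 339--411.

\bibitem{Yau93} S.-T. Yau, \emph{Open problems in geometry}, Proc. Sympos. Pure Math. 54, Part 1 (1993), 1--28.

\bibitem{Zhang} S. Zhang, \emph{Positive holomorphic sectional curvature on rational surfaces}, arXiv:2606.23333.

\end{thebibliography}

\end{document}
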